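\documentclass[11pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\wh}{\widehat}

\title{A power saving in Hua's lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every integer polynomial of degree $d\geq 4$, Hua's bound for the $2^j$-th moment of the associated Weyl sum can be improved by a power whenever $3\leq j\leq d-1$. These are all the cases in which an improvement is possible. The key step is a mean square estimate for the asymmetric additive energy.
\end{abstract}

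\maketitle

\section{Introduction}

Let $f\in\Z[x]$ have degree $d$, and let $B$ be a positive integer. Put
\[
S(\alpha)=\sum_{1\leq x\leq B}e(\alpha f(x)),\qquad I_p(B)=\int_0^1|S(\alpha)|^p\,d\alpha,
\]
where $e(t)=e^{2\pi i t}$. For a positive integer $s$, the moment $I_{2s}(B)$ is the number of solutions of
\[
f(x_1)+\dots+f(x_s)=f(y_1)+\dots+f(y_s),\qquad 1\leq x_i,y_i\leq B.
\]
In 1938 Hua~\cite{Hua} proved that
\begin{equation}\label{eq:hua}
I_{2^j}(B)\ll_{f,\epsilon}B^{2^j-j+\epsilon}\qquad(1\leq j\leq d).
\end{equation}
Diagonal solutions show that the exponent cannot be lowered for $j=1$ or $j=2$, and a neighbourhood of $\alpha=0$ shows the same for $j=d$. For the remaining $j$ the true exponent is expected to be smaller.

Several methods go beyond~\eqref{eq:hua} when the degree or the number of variables is large. Heath-Brown~\cite{HB} reduced the number of variables in the case $j=d$ for $f(x)=x^d$ with $d\geq6$. Bourgain~\cite{Bourgain} and Wooley~\cite[Corollary 14.2]{Wooley} obtained $I_{s(s+1)}(B)\ll B^{s^2+\epsilon}$ for $s\leq d$ from Vinogradov's mean value theorem. By interpolation this improves~\eqref{eq:hua} for $5\leq j\leq d-1$, but not for $j=3$ or $j=4$. The determinant method gives savings in low moments when $d$ is large; see Browning and Heath-Brown~\cite{BHB}, Browning~\cite{Browning}, and Salberger and Wooley~\cite{SW}. There are also much stronger bounds for powers of smooth numbers~\cite{VaughanIter}, which do not apply to $S(\alpha)$. For small degrees, as far as we know, Hua's exponents $5$ and $12$ for the eighth and sixteenth moments have never been lowered (compare the summary in~\cite{MOS}).

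We obtain a power saving in every case where one is possible.

\begin{theorem}\label{theo:hua}
Let $f\in\Z[x]$ have degree $d\geq4$, and let $3\leq j\leq d-1$. Then
\[
I_{2^j}(B)\ll_{f,\epsilon}B^{2^j-j-\delta_j+\epsilon},\qquad\text{where }\ \delta_j=\frac{1}{35\cdot2^j}.
\]
\end{theorem}

The heart of the matter is the case $j=3$. For $k\in\Z$, let $E_f(B;k)$ count the solutions of
\[
f(x_1)+f(x_2)=f(x_3)+f(x_4)+k,\qquad 1\leq x_i\leq B.
\]
For $k\neq0$ this is the \emph{asymmetric additive energy} of $f$, and McGrath~\cite{McGrath} showed that it is $O_f(B^{2-1/(50d)})$ whenever $d\geq3$. The moment $I_8(B)$ is the sum of the squares of these quantities, and we will deduce Theorem~\ref{theo:hua} from the following estimate.

\begin{theorem}\label{theo:main}
Let $f\in\Z[x]$ have degree $d\geq4$. Then
\[
\sum_{k\in\Z}E_f(B;k)^2=I_8(B)\ll_{f,\epsilon}B^{5-1/280+\epsilon}.
\]
\end{theorem}

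The condition $d\geq4$ is necessary, since $I_8(B)\gg B^5$ for cubics. As $\sum_kE_f(B;k)=B^4$, a pointwise argument would need $E_f(B;k)\ll B^{1-\delta}$ for most $k$ to beat Hua's exponent. Our proof is elementary and involves no pointwise estimate of this kind. The saving $1/280$ has not been optimised, and it falls far short of the conjectured bound $I_8(B)\ll B^{4+\epsilon}$.

\subsection{Applications}

Let $\lambda(p)$ be the function on $[2,2^d]$ which takes the value $2^j-j$ at $p=2^j$ and is linear between consecutive powers of two. H\"older's inequality and~\eqref{eq:hua} give $I_p(B)\ll B^{\lambda(p)+\epsilon}$. Using Theorem~\ref{theo:hua} at whichever endpoints it covers, we improve the whole of this range between the sharp values $p=4$ and $p=2^d$.

\begin{corollary}[Intermediate moments]\label{cor:moments}
Let $f\in\Z[x]$ have degree $d\geq4$. For each real $p$ with $4<p<2^d$ there is an $\eta>0$ such that $I_p(B)\ll_{f,p} B^{\lambda(p)-\eta}$. In particular,
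\[
I_6(B)\ll_{f,\epsilon}B^{7/2-1/560+\epsilon}.
\]
\end{corollary}

Our second application is to Waring's problem for polynomials. Hua's lemma yields the asymptotic formula for sums of seventeen values of a quartic polynomial. For $f(x)=x^4$, Vaughan~\cite{VaughanSmall} reached sixteen variables with a logarithmic saving in the error term, by a method which uses the homogeneity of $f$. We obtain a power saving with sixteen variables for every quartic.

\begin{corollary}[Sixteen values of a quartic]\label{cor:waring}
Let $f\in\Z[x]$ have degree $4$ and leading coefficient $a>0$. The number of solutions of $f(x_1)+\dots+f(x_{16})=n$ in positive integers is
\[
\frac{\Gamma(5/4)^{16}}{6a^4}\,\mathfrak{S}_f(n)\,n^3+O_{f,\epsilon}\big(n^{3-1/1120+\epsilon}\big),
\]
where
\[
\mathfrak{S}_f(n)=\sum_{q=1}^\infty\sum_{\substack{1\leq b\leq q\\(b,q)=1}}G(q,b)^{16}e(-bn/q),\qquad G(q,b)=\frac1q\sum_{x=1}^qe(bf(x)/q).
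\]
\end{corollary}

This is proved in Section~\ref{section:waring}.

\subsection{Deducing Theorem~\ref{theo:hua} from Theorem~\ref{theo:main}}

Since $\delta_3=1/280$, the case $j=3$ is Theorem~\ref{theo:main}. Suppose that Theorem~\ref{theo:hua} holds for some $j$ with $3\leq j\leq d-2$. We use the notation of Section~\ref{section:notation}, and the classical estimate
\begin{equation}\label{eq:davenport}
\int_0^1|S|^{2^j}|\wh X|^2\,d\alpha\ll B^{2^j-1}\big(|X|+B^{-j/2+\epsilon}|X|^{3/2}\big)\qquad(1\leq j\leq d-2),
\end{equation}
valid for all finite $X\subset\Z$, whose proof is recalled in Section~\ref{section:diff}.

Let $g(n)$ be the number of representations of $n$ as a sum of $2^{j-1}$ values $f(x)$ with $1\leq x\leq B$. Then
\[
\|g\|_1=B^{2^{j-1}},\qquad\|g\|_2^2=I_{2^j}(B),\qquad I_{2^{j+1}}(B)=\int_0^1|S|^{2^j}|\wh g|^2\,d\alpha.
\]
The Fourier coefficients of $|S|^{2^j}$ are non-negative, so the last integral does not decrease if $g$ is replaced by a majorant. By a dyadic decomposition and Cauchy's inequality, there is therefore a set $X=\{n:\tau\leq g(n)<2\tau\}$ with
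\[
I_{2^{j+1}}(B)\ll B^\epsilon\tau^2\int_0^1|S|^{2^j}|\wh X|^2\,d\alpha.
\]
Now $\tau|X|\leq\|g\|_1$ and $\tau^2|X|\leq\|g\|_2^2$. Hence~\eqref{eq:davenport} gives
\[
I_{2^{j+1}}(B)\ll B^{2^j-1+\epsilon}\Big(I_{2^j}(B)+B^{2^{j-1}-j/2}I_{2^j}(B)^{1/2}\Big)\ll B^{2^{j+1}-(j+1)-\delta_j/2+\epsilon}.
\]
As $\delta_{j+1}=\delta_j/2$, Theorem~\ref{theo:hua} follows by induction.

\section{Proof outline of Theorem~\ref{theo:main}}

This section is heuristic, and we ignore factors of $B^\epsilon$ in it. Write $A=\{f(1),\dots,f(B)\}$ and $D=(A-A)\setminus\{0\}$, so that $|D|\approx B^2$. For a set $X$, put $X_n=X\cap(X-n)$.

Suppose that $I_8(B)\approx B^5$. This could happen because a few integers $k$ have $E_f(B;k)$ much larger than $B$. In Section~\ref{section:weight} we recast Hua's own argument so as to remove this possibility. We are left with a model in which $|D-D|\approx B^3$ and every element of $D-D$ has about $B$ representations. Suppose also that every element of $X=D+A$ has about $\tau$ representations, so that $|X|\approx B^3/\tau$. We show that no value of $\tau$ is possible.

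\subsection{The case where $\tau$ is large}

For $n\in D-D$ we have $|D_n|\approx B$. The set $X_n$ contains $D_n+A$, which has about $B^2$ elements by the divisor bound. Consequently
\[
\int_0^1|S|^4|\wh X|^2\,d\alpha=\sum_nE_f(B;n)|X_n|\gtrsim B^3\cdot B\cdot B^2=B^6.
\]
Because $d\geq4$, we may use~\eqref{eq:davenport} with $j=2$, which bounds the integral by $B^{13/2}\tau^{-3/2}$. Thus $\tau\lesssim B^{1/3}$.

\subsection{The case where $\tau$ is small}

Davenport's method shows that $|U-A|\gtrsim B|U|^{3/4}$ for every finite set $U$. Taking $U=X$ gives $\tau\gtrsim B^{1/3}$, which just fails to give a contradiction. We apply the inequality instead to each of the sets $X_n$ with $n\in D$, and use the inclusion $X_n-A\subset(X-A)_n$. This leads to
\[
|X-A|\gtrsim B^{12/11}|X|^{8/11},
\]
and hence to $\tau\gtrsim B^{3/8}$. The gap between $1/3$ and $3/8$ is the source of our saving.

\subsection{Relation to earlier methods}

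The estimates of Section~\ref{section:diff} are due in substance to Weyl, Hua and Davenport~\cite{Davenport}; see~\cite[Chapters 2 and 6]{VaughanBook}. The inclusions used above are those of Katz and Koester~\cite{KK}. Schoen and Shkredov~\cite{SS} used them to improve bounds for sumsets of convex sets, and Bradshaw, Hanson and Rudnev~\cite{BHR} have analogues of Hua's lemma for higher convex sets, with weaker exponents than~\eqref{eq:hua}. The idea of studying near-equality between successive energies comes from Bateman and Katz~\cite{BK}. The argument for small $\tau$ was suggested by Palatini's lemma on the dimensions of successive secant varieties (see~\cite{Adlandsvik}). No result from these last five papers is used below.

\section{Notation}\label{section:notation}

From now on $f\in\Z[x]$ is fixed and has degree $d\geq4$, and $B$ is large. Implied constants may depend on $f$ and $\epsilon$, and the value of $\epsilon>0$ may change between occurrences. We write $[B]=\{1,\dots,B\}$. Arguments of $f$ denoted by $x,x',x_i$ or $z$ range over $[B]$. The letters $W,X,Y,Z,\cR$ denote finite sets of integers.

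For a finitely supported function $g$ on $\Z$, put $\wh g(\alpha)=\sum_ng(n)e(\alpha n)$, and write $\wh X$ for $\wh{1_X}$. We set
\[
X_n=\{u\in X:u+n\in X\},\qquad\cE(X)=\sum_n|X_n|^2=\int_0^1|\wh X|^4\,d\alpha.
\]
Thus $|X_n|$ is the $n$-th Fourier coefficient of $|\wh X|^2$, and $\sum_n|X_n|=|X|^2$. Note that $\|\wh g\|_4\leq\|\wh h\|_4$ whenever $0\leq g\leq h$.

Let $r_m(n)$ be the number of representations
\[
n=f(x_1)-f(x_2)+f(x_3)-\dots+(-1)^{m-1}f(x_m).
\]
Then $\sum_nr_m(n)=B^m$, and $\wh{r_m}=|S|^m$ for even $m$. In particular $r_4(n)=E_f(B;n)$. We put
\[
D=\{n\neq0:r_2(n)>0\},
\]
so that $D=-D$ and $|D|\leq B^2$. Finally, for either choice of sign, let
\[
N^\pm(X,Y)=\#\{(u,x)\in X\times[B]:u\pm f(x)\in Y\}.
\]

\section{Differencing estimates}\label{section:diff}

Write $\Delta_hf(x)=f(x+h)-f(x)$, and $\Delta_\bh=\Delta_{h_1}\cdots\Delta_{h_j}$ for $\bh=(h_1,\dots,h_j)$. Let $1\leq j\leq d-1$. For $n\neq0$ we define
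\[
c_j(n)=\#\{(\bh,x)\in\Z^j\times[B]:\ \max_i|h_i|<B,\ \Delta_\bh f(x)=n\},
\]
and we set $c_j(0)=0$.

We have $\Delta_\bh f(x)=h_1\cdots h_j\,p(x;\bh)$, where $p$ has integer coefficients and, for each $\bh$, has degree $d-j\geq1$ in $x$. If $\Delta_\bh f(x)=n\neq0$, then each $h_i$ divides $n$, we have $|n|\ll B^d$, and $\bh$ leaves at most $d$ choices for $x$. Hence
\begin{equation}\label{eq:cj}
c_j(n)\ll B^\epsilon,\qquad\sum_nc_j(n)\ll B^{j+1}.
\end{equation}
The same factorisation shows that $\Delta_\bh f(x)=0$ for only $O(B^j)$ pairs $(\bh,x)$ in the above range. Also $r_2(n)\leq c_1(n)$ for $n\neq0$, and so
\begin{equation}\label{eq:r2}
r_2\ll B\,1_{\{0\}}+B^\epsilon1_D.
\end{equation}

For finitely supported $g\geq0$, put
\[
T_j(g)=\sum_{u,v}c_j(v-u)g(u)g(v),\qquad T_j(X)=T_j(1_X)=\sum_nc_j(n)|X_n|.
\]
By~\eqref{eq:cj},
\begin{equation}\label{eq:Ttrivial}
T_j(g)\ll B^\epsilon\|g\|_1^2\qquad(1\leq j\leq d-1).
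\end{equation}

\begin{lemma}[Weyl, Hua]\label{lemma:weyl}
For $1\leq j\leq d-1$ and finitely supported $g\geq0$, we have
\[
\int_0^1|S|^{2^j}|\wh g|^2\,d\alpha\ll B^{2^j-1}\|g\|_2^2+B^{2^j-j-1}T_j(g).
\]
\end{lemma}

\begin{proof}
Weyl differencing~\cite[Lemma 2.3]{VaughanBook} gives
\[
|S(\alpha)|^{2^j}\leq(2B)^{2^j-j-1}\sum_{|h_1|,\dots,|h_j|<B}\ \sum_{x\in J(\bh)}e(\alpha\Delta_\bh f(x))
\]
for certain intervals $J(\bh)\subset[B]$. Multiply by $|\wh g|^2$ and integrate. A pair $(\bh,x)$ with $\Delta_\bh f(x)=n$ contributes $\sum_ug(u)g(u+n)$, which is non-negative. The pairs with $n=0$ contribute $O(B^j\|g\|_2^2)$, and the others at most $T_j(g)$.
\end{proof}

\begin{lemma}[Davenport]\label{lemma:davenport}
For $1\leq j\leq d-2$ we have
\[
T_j(X)\ll B^j|X|+\big(B^j|X|\,T_{j+1}(X)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $u\in X$ and $\bh$ with $0<|h_i|<B$, let $m(u,\bh)$ be the number of $x$ such that $\Delta_\bh f(x)\neq0$ and $u+\Delta_\bh f(x)\in X$. Then $T_j(X)=\sum m(u,\bh)$, so that
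\[
T_j(X)^2\leq(2B)^j|X|\sum_{u,\bh}m(u,\bh)^2.
\]
The last sum counts tuples $(u,\bh,x,x')$. At most $d\,T_j(X)$ of them have $\Delta_\bh f(x)=\Delta_\bh f(x')$. On the others, the map
\[
(u,\bh,x,x')\longmapsto\big(u+\Delta_\bh f(x),\,(\bh,x'-x),\,x\big)
\]
is an injection into the set of triples counted by $T_{j+1}(X)$. Therefore
\[
T_j(X)^2\ll B^j|X|\big(T_j(X)+T_{j+1}(X)\big),
\]
which implies the lemma.
\end{proof}

Combining Lemma~\ref{lemma:davenport} with~\eqref{eq:Ttrivial}, we find that
\begin{equation}\label{eq:Tj}
T_j(X)\ll B^j|X|+B^{j/2+\epsilon}|X|^{3/2}\qquad(1\leq j\leq d-2).
\end{equation}
Together with Lemma~\ref{lemma:weyl}, this proves~\eqref{eq:davenport}.

The hypothesis $d\geq4$ enters the proof of Theorem~\ref{theo:main} through the next lemma. We define
\[
\Lambda(X)=\int_0^1|S|^4|\wh X|^2\,d\alpha+B\,T_2(X).
\]

\begin{lemma}\label{lemma:expansion}
The following bounds hold.
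\begin{enumerate}[label=\textup{(\roman*)}]
\item For all $X$ and $Y$,
\[
N^\pm(X,Y)^2\ll B^\epsilon|Y|\min\big\{B|X|+|X|^2,\ B|X|^{5/4}\big\}.
\]
\item If $1\leq\tau\leq B$ and $r_3(u)\geq\tau$ for all $u\in X$, then
\[
|X|\leq B^3\tau^{-1},\qquad\Lambda(X)\ll B^{13/2+\epsilon}\tau^{-3/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Using~\eqref{eq:Ttrivial} when $|X|\leq B^2$, and~\eqref{eq:Tj} with $j=2$ otherwise, we obtain
\begin{equation}\label{eq:T2}
T_2(X)\ll B^{1+\epsilon}|X|^{3/2}.
\end{equation}
Lemma~\ref{lemma:davenport} then gives $T_1(X)\ll B^{1+\epsilon}|X|^{5/4}$, while~\eqref{eq:Ttrivial} gives $T_1(X)\ll B^\epsilon|X|^2$. By Cauchy's inequality and Lemma~\ref{lemma:weyl},
\[
N^\pm(X,Y)^2\leq|Y|\int_0^1|S|^2|\wh X|^2\,d\alpha\ll|Y|\big(B|X|+T_1(X)\big).
\]
This proves (i).

The first bound in (ii) holds because $\sum_ur_3(u)=B^3$. By Lemma~\ref{lemma:weyl} and~\eqref{eq:T2},
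\[
\Lambda(X)\ll B^3|X|+B^{2+\epsilon}|X|^{3/2}\leq B^6\tau^{-1}+B^{13/2+\epsilon}\tau^{-3/2}.
\]
The second term dominates since $\tau\leq B$.
\end{proof}

\section{Reduction to a bounded weight}\label{section:weight}

As $|S|^2=\wh{r_2}$, the bound~\eqref{eq:r2} shows that
\begin{equation}\label{eq:I8}
I_8(B)\ll B^4+B^\epsilon\cE(D).
\end{equation}
We will estimate $\cE(D)$ by means of the weight
\[
w(n)=\min\{r_4(n),B\}+B\,c_2(n).
\]
It is finitely supported and takes non-negative integer values. By~\eqref{eq:cj} and the definition of $\Lambda$,
\begin{equation}\label{eq:w}
w(n)\ll B^{1+\epsilon},\qquad\sum_nw(n)\ll B^4,\qquad\sum_nw(n)|X_n|\leq\Lambda(X).
\end{equation}

\begin{lemma}\label{lemma:weight}
For every $W\subset D$ we have
\[
\cE(W)\leq4\sum_nw(n)|W_n|=4\sum_{v,v'\in W}w(v-v').
\]
\end{lemma}

\begin{proof}
We always have $|W_n|\leq r_4(n)$. So if $|W_n|<4B$, then
\[
|W_n|^2\leq4\min\{r_4(n),B\}\,|W_n|.
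\]

To treat the remaining $n$, fix for each $v\in W$ one representation $v=\Delta_hf(x)$ with $|h|<B$ and $x\in[B]$, and call $h$ the label of $v$. There are fewer than $2B$ labels. If $|W_n|\geq4B$, then by Cauchy's inequality the number of ordered pairs of distinct elements $v,v'\in W_n$ with a common label is at least
\[
\frac{|W_n|^2}{2B}-|W_n|\geq\frac{|W_n|^2}{4B}.
\]
Given such a triple $(n,v,v')$, write $v=\Delta_hf(x)$ and $v'=\Delta_hf(x')$, and put $u=v+n$ and $\bh=(h,x'-x)$. Then $\Delta_\bh f(x)=v'-v\neq0$, and both $u$ and $u+\Delta_\bh f(x)=v'+n$ lie in $W$. Thus $(u,\bh,x)$ is counted by $T_2(W)$, and it determines $(n,v,v')$. It follows that
\[
\sum_{n:\,|W_n|\geq4B}|W_n|^2\leq4B\,T_2(W)=4B\sum_nc_2(n)|W_n|.
\]
Adding the two contributions completes the proof.
\end{proof}

In particular, \eqref{eq:I8} and~\eqref{eq:w} recover Hua's bound in the form
\begin{equation}\label{eq:hua8}
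\cE(D)\ll B^{5+\epsilon},\qquad I_8(B)\ll B^{5+\epsilon}.
\end{equation}

\section{Sums of three values with many representations}

The following proposition makes precise the first half of the outline.

\begin{prop}\label{prop:rich}
Given $\cR$ and $x\in[B]$, let $W^{(x)}=\{v\in D:v+f(x)\in\cR\}$. Then
\[
\sum_{x\in[B]}\cE(W^{(x)})\ll B^{3+\epsilon}\Lambda(\cR)^{1/2}.
\]
\end{prop}

\begin{proof}
An integer $v$ lies in $(W^{(x)})_n$ precisely when $v\in D_n$ and $v+f(x)\in\cR_n$. Hence
\[
\sum_{x\in[B]}|(W^{(x)})_n|=N^+(D_n,\cR_n).
\]
By Lemma~\ref{lemma:weight}, Lemma~\ref{lemma:expansion}(i) and Cauchy's inequality,
\begin{align*}
\sum_{x\in[B]}\cE(W^{(x)})&\leq4\sum_nw(n)N^+(D_n,\cR_n)\\
&\ll B^\epsilon\sum_nw(n)|\cR_n|^{1/2}\big(B|D_n|+|D_n|^2\big)^{1/2}\\
&\leq B^\epsilon\bigg(\sum_nw(n)|\cR_n|\bigg)^{1/2}\bigg(\sum_nw(n)\big(B|D_n|+|D_n|^2\big)\bigg)^{1/2}.
\end{align*}
The first sum in the last line is at most $\Lambda(\cR)$, by~\eqref{eq:w}. By~\eqref{eq:w} and~\eqref{eq:hua8}, the second is
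\[
\ll B^{1+\epsilon}\big(B|D|^2+\cE(D)\big)\ll B^{6+\epsilon}.\qedhere
\]
\end{proof}

\section{Sums of three values with few representations}

We begin by showing that, for the sets $X$ of interest, the sizes of the sets $X_n$ with $n\in D$ are controlled in mean square.

\begin{lemma}\label{lemma:spread}
Let $\tau\geq1$, and suppose that $r_3(u)\geq\tau$ for all $u\in X$. Then
\[
\sum_{n\in D}|X_n|^2\ll B^{8+\epsilon}\tau^{-4}.
\]
\end{lemma}

\begin{proof}
We have $\tau^2|X_n|\leq\sum_ur_3(u)r_3(u+n)=r_6(n)$. So it suffices to show that $g=r_61_D$ satisfies $\|g\|_2^2\ll B^{8+\epsilon}$. By Parseval's identity and Cauchy's inequality,
\[
\|g\|_2^2=\int_0^1|S|^6\,\overline{\wh g}\,d\alpha\leq I_8(B)^{1/2}\bigg(\int_0^1|S|^4|\wh g|^2\,d\alpha\bigg)^{1/2}.
\]
Since $g$ is supported on $D$, we have $\|g\|_1^2\leq B^2\|g\|_2^2$. Lemma~\ref{lemma:weyl} and~\eqref{eq:Ttrivial} now give
\[
\int_0^1|S|^4|\wh g|^2\,d\alpha\ll B^3\|g\|_2^2+B^{1+\epsilon}\|g\|_1^2\ll B^{3+\epsilon}\|g\|_2^2.
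\]
Therefore $\|g\|_2^2\ll B^{3+\epsilon}I_8(B)$, and the lemma follows from~\eqref{eq:hua8}.
\end{proof}

\begin{prop}\label{prop:poor}
Let $1\leq\tau\leq B$, and suppose that $r_3(u)\geq\tau$ for all $u\in X$. Then for every $Y$,
\[
\tau N^-(X,Y)\ll\tau^{1/2}B^2|Y|^{1/2}+\tau^{1/5}B^{109/40+\epsilon}|Y|^{2/5}.
\]
\end{prop}

\begin{proof}
Write $M=N^-(X,Y)$, and assume that $M>0$. For $y\in\Z$, let $\nu(y)$ be the number of $x$ with $y+f(x)\in X$. Then $\wh\nu=\wh X\,\overline S$ and $M=\sum_{y\in Y}\nu(y)$. The set
\[
Z=\Big\{y\in Y:\nu(y)\geq\frac{M}{2|Y|}\Big\}
\]
satisfies $N^-(X,Z)\geq M/2$. Moreover,
\begin{equation}\label{eq:Zn}
\frac{M^2}{4|Y|^2}\sum_{n\in D}|Z_n|\leq\sum_nr_2(n)\sum_y\nu(y)\nu(y+n)=\int_0^1|S|^4|\wh X|^2\,d\alpha\leq\Lambda(X).
\end{equation}

Let $P$ be the number of triples $(u,x,z)\in X\times[B]^2$ such that both $u-f(x)$ and $u-f(z)$ lie in $Z$. By Cauchy's inequality,
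\begin{equation}\label{eq:P}
P\geq\frac{M^2}{4|X|}.
\end{equation}
If $P\leq2dB|Y|$, then $M^2\ll B|X||Y|\leq B^4\tau^{-1}|Y|$, and the proposition holds. We may therefore suppose that $P>2dB|Y|$.

Group the triples according to the value of $(u-f(x),z)\in Z\times[B]$. By Cauchy's inequality there are at least $P^2/(B|Y|)$ ordered pairs of triples $(u,x,z)$, $(u',x',z)$ with
\[
u-f(x)=u'-f(x').
\]
At most $dP$ of these pairs have $u=u'$, and so at least $P^2/(2B|Y|)$ have $u\neq u'$. For such a pair, put $n=u'-u=f(x')-f(x)$. Then $n\in D$ and $u\in X_n$. Since $u-f(z)$ and $u'-f(z)$ both lie in $Z$, we also have $u-f(z)\in Z_n$. The pair is determined by $(x,x',u,z)$. Thus, by~\eqref{eq:P},
\[
\frac{M^4}{B|X|^2|Y|}\ll\sum_{n\in D}r_2(n)N^-(X_n,Z_n).
\]

We bound the right-hand side by~\eqref{eq:r2}, the second estimate in Lemma~\ref{lemma:expansion}(i), and H\"older's inequality. This gives
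\begin{align*}
\frac{M^4}{B|X|^2|Y|}&\ll B^{1/2+\epsilon}\sum_{n\in D}|X_n|^{5/8}|Z_n|^{1/2}\\
&\leq B^{1/2+\epsilon}|D|^{3/16}\bigg(\sum_{n\in D}|X_n|^2\bigg)^{5/16}\bigg(\sum_{n\in D}|Z_n|\bigg)^{1/2}.
\end{align*}
Inserting~\eqref{eq:Zn} and $|D|\leq B^2$, we arrive at
\[
M^5\ll B^{15/8+\epsilon}|X|^2|Y|^2\bigg(\sum_{n\in D}|X_n|^2\bigg)^{5/16}\Lambda(X)^{1/2}.
\]
Finally, Lemma~\ref{lemma:expansion}(ii) and Lemma~\ref{lemma:spread} yield
\[
M^5\ll B^{15/8+\epsilon}\cdot\frac{B^6}{\tau^2}\cdot|Y|^2\cdot\frac{B^{5/2}}{\tau^{5/4}}\cdot\frac{B^{13/4}}{\tau^{3/4}}=B^{109/8+\epsilon}\tau^{-4}|Y|^2.
\]
The proposition follows on multiplying by $\tau^5$ and taking fifth roots.
\end{proof}

\section{Final estimates}

We now prove Theorem~\ref{theo:main}. Let $1\leq\rho,K\leq B$ be parameters, and put
\[
\cR=\{u\in\Z:r_3(u)>\rho\}.
\]
Let $D^\sharp$ be the set of $v\in D$ such that $v+f(x)\in\cR$ for at least $B/K$ values of $x$, and let $D^\flat=D\setminus D^\sharp$. The triangle inequality in $L^4$ gives
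\begin{equation}\label{eq:split}
\cE(D)\leq8\,\cE(D^\sharp)+8\,\cE(D^\flat).
\end{equation}

With $W^{(x)}$ as in Proposition~\ref{prop:rich}, we have
\[
1_{D^\sharp}\leq\frac KB\sum_{x\in[B]}1_{W^{(x)}}.
\]
By the monotonicity and convexity of $g\mapsto\|\wh g\|_4^4$ on non-negative functions, followed by Proposition~\ref{prop:rich} and Lemma~\ref{lemma:expansion}(ii), we deduce that
\begin{equation}\label{eq:sharp}
\cE(D^\sharp)\leq\frac{K^4}B\sum_{x\in[B]}\cE(W^{(x)})\ll K^4B^{2+\epsilon}\Lambda(\cR)^{1/2}\ll K^4B^{21/4+\epsilon}\rho^{-3/4}.
\end{equation}

We turn to $D^\flat$. If $v'\in D$, then $-v'=f(x)-f(z)$ for some $x,z\in[B]$. Lemma~\ref{lemma:weight} therefore gives
\[
\cE(D^\flat)\leq4\sum_{v\in D^\flat}\ \sum_{x,z\in[B]}w\big(v+f(x)-f(z)\big).
\]
By the definition of $D^\flat$, at most $B^2\cdot(B/K)\cdot B$ terms have $v+f(x)\in\cR$. By~\eqref{eq:w}, they contribute $O(B^{5+\epsilon}/K)$.

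Each integer $u$ is equal to $v+f(x)$ for at most $r_3(u)$ pairs $(v,x)\in D\times[B]$. So the sum of the remaining terms is at most
\[
\sum_{u:\,r_3(u)\leq\rho}r_3(u)\sum_{z\in[B]}w(u-f(z)).
\]
Divide the values of $r_3$ and $w$ into dyadic ranges. We find that this is $O(B^\epsilon R\tau N^-(X,Y))$ for some $1\leq\tau\leq\rho$ and $1\leq R\ll B^{1+\epsilon}$, where
\[
X=\{u:\tau\leq r_3(u)<2\tau\},\qquad Y=\{n:R\leq w(n)<2R\}.
\]
By~\eqref{eq:w} we have $|Y|\ll B^4/R$. Hence Proposition~\ref{prop:poor} gives
\[
R\tau N^-(X,Y)\ll\tau^{1/2}R^{1/2}B^4+\tau^{1/5}R^{3/5}B^{173/40+\epsilon},
\]
and we conclude that
\begin{equation}\label{eq:flat}
\cE(D^\flat)\ll B^\epsilon\big(B^5K^{-1}+\rho^{1/2}B^{9/2}+\rho^{1/5}B^{197/40}\big).
\end{equation}

Collecting~\eqref{eq:I8}, \eqref{eq:split}, \eqref{eq:sharp} and~\eqref{eq:flat}, we obtain
\[
I_8(B)\ll B^\epsilon\big(K^4B^{21/4}\rho^{-3/4}+B^5K^{-1}+\rho^{1/5}B^{197/40}+\rho^{1/2}B^{9/2}\big).
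\]
Choose $\rho=B^{5/14}$ and $K=B^{1/280}$. Each of the first three terms in the bracket then equals $B^{1399/280}=B^{5-1/280}$, and the fourth is $B^{131/28}$, which is smaller. This proves Theorem~\ref{theo:main}.

\section{Proof of Corollary~\ref{cor:waring}}\label{section:waring}

Let $d=4$, let $n$ be large, and take $B=\lfloor2(n/a)^{1/4}\rfloor$. All the solutions to be counted lie in $[B]^{16}$, so their number is
\[
\int_0^1S(\alpha)^{16}e(-\alpha n)\,d\alpha.
\]
Put $Q=B^{1/10}$. Let $\mathfrak M\subset\mathbb R/\Z$ be the union of the disjoint arcs $|\alpha-b/q|\leq QB^{-4}$ with $1\leq b\leq q\leq Q$ and $(b,q)=1$, and let $\mathfrak m$ be its complement.

The major arcs are standard. Write $v(\beta)=\int_0^Be(\beta at^4)\,dt$. By~\cite[Theorems 7.1 and 7.3]{VaughanBook},
\[
G(q,b)\ll q^{-1/4+\epsilon},\qquad v(\beta)\ll B(1+B^4|\beta|)^{-1/4}.
\]
Splitting $x$ into residue classes modulo $q$ shows that $S(b/q+\beta)=G(q,b)v(\beta)+O(Q^2)$ on $\mathfrak M$. The measure of $\mathfrak M$ is $O(Q^3B^{-4})$, so this approximation costs $O(Q^5B^{11})$. Completing the singular series and the singular integral costs $O(B^{12+\epsilon}Q^{-2})$. Since $aB^4>n$, Fourier inversion gives
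\[
\int_{\mathbb R}v(\beta)^{16}e(-\beta n)\,d\beta=\frac{\Gamma(5/4)^{16}}{\Gamma(4)}\,\frac{n^3}{a^4}.
\]
Hence $\mathfrak M$ contributes the stated main term, with an error $O(B^{12-1/5+\epsilon})$.

For the minor arcs we use the following case of a theorem of Baker~\cite{Baker}, in the form given in~\cite[Lemma 2.6]{BCS}. Fix $\epsilon>0$ and let $B$ be large. If $1\leq H<B^{1/8-\epsilon}$ and $|S(\alpha)|\geq B/H$, then there are integers $q$ and $r$ with
\[
1\leq q\leq H^4B^\epsilon,\qquad|qa\alpha-r|\leq H^4B^{-4+\epsilon}.
\]
The set of such $\alpha$ has measure $O(H^8B^{-4+2\epsilon})$, and it lies in $\mathfrak M$ unless $aH^4B^\epsilon>Q$. So the part of $\mathfrak m$ on which $B/H\leq|S(\alpha)|\leq2B/H$ contributes
\[
\ll B^{12+\epsilon}H^{-8}\ll B^{12+\epsilon}Q^{-2}.
\]
Summing dyadically over $H$ accounts for all $\alpha\in\mathfrak m$ except those with $S(\alpha)\ll B^{7/8+\epsilon}$. By Theorem~\ref{theo:main}, these contribute
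\[
\ll B^{7+\epsilon}I_8(B)\ll B^{12-1/280+\epsilon}.
\]
Since $B\asymp n^{1/4}$, the corollary follows.

\end{document}
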